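\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Determinantal and toric syzygies in positive characteristic]
{Syzygies of determinantal rings and of toric rings of Ferrers graphs in positive characteristic}
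\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The toric ring of a rectangular Ferrers graph is defined by the $2\times 2$ minors of a generic matrix. More generally, let $I_t$ be the ideal of $t\times t$ minors of a generic $m\times n$ matrix, where $2\le t\le m\le n$. Lascoux computed its Betti numbers in characteristic zero, and Hashimoto found that they can be larger in characteristic three. We prove that, for an odd prime $p$, Lascoux's Betti numbers are correct in characteristic $p$ if and only if $p>m-t$. In characteristic two they fail whenever $m\ge t+3$ and $n\ge t+8$, and the bound on $m$ is optimal. Thus every prime affects the syzygies of the toric ring of some Ferrers graph. We also show that every prime occurs as torsion in the homology of a chessboard complex, and every odd prime in that of a matching complex.
\end{abstract}

\maketitle

\section{Introduction}

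Let $R$ be the polynomial ring over a field $K$ in the entries of a generic $m\times n$ matrix, and let $I_t\subset R$ be the ideal of $t\times t$ minors, where $2\le t\le m\le n$. The graded Betti numbers $\dim_K\Tor_i^R(R/I_t,K)_d$ depend on $K$ only through its characteristic $p$. We denote them by $\beta^p_{i,d}$. One always has $\beta^p_{i,d}\ge\beta^0_{i,d}$, and we call the prime $p$ \emph{exceptional} if one of these inequalities is strict.

A partition $\lambda$ determines the \emph{Ferrers graph} $G_\lambda$, with edges $x_iy_j$ for $j\le\lambda_i$, and its \emph{toric ring} $K[G_\lambda]=K[x_iy_j \mid j\le\lambda_i]$. When $\lambda$ is a rectangle, $G_\lambda$ is the complete bipartite graph $K_{m,n}$ and its toric ring is $R/I_2$. The squarefree part of the resolution of this ring is governed by the \emph{chessboard complex} $M_{d,d}$, whose faces are the matchings of $K_{d,d}$. The \emph{matching complex} $M_N$ of the complete graph on $N$ vertices plays the same role for symmetric matrices \cite{RR}. Table 1 lists the first instances of our results for these objects.

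\begin{center}
\medskip
\begin{tabular}{l|cccccc}
$p$ & $2$ & $3$ & $5$ & $7$ & $11$ & $13$\\ \hline
$p$ is exceptional for & $K_{5,10}$ & $K_{5,5}$ & $K_{7,7}$ & $K_{9,9}$ & $K_{13,13}$ & $K_{15,15}$\\
$p$-torsion in & $M_{10,10}$ & $M_{5,5}$ & $M_{11,11}$ & $M_{19,19}$ & $M_{41,41}$ & $M_{55,55}$\\
$p$-torsion in & & $M_7$ & $M_{14}$ & $M_{23}$ & $M_{47}$ & $M_{62}$
\end{tabular}

\smallskip
{\bf Table 1.} The column $p=3$ and the last row were known before.
\medskip
\end{center}

Corso and Nagel \cite{CN} constructed a minimal cellular resolution of the edge ideal of every Ferrers graph, valid over all fields. The Betti numbers of the powers of these ideals do not depend on the field either \cite{HV}. Corso and Nagel also identified $K[G_\lambda]$ with a ladder determinantal ring and computed its Hilbert series and regularity. Asking for its minimal resolution leads, already for rectangles, to the classical problem of resolving determinantal ideals in arbitrary characteristic.

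Lascoux \cite{La} solved that problem in characteristic zero. There are no exceptional primes if $m=t$ (Eagon and Northcott \cite{EN}), if $m=t+1$ (Akin, Buchsbaum and Weyman \cite{ABW1}), or if $m=t+2$ (Hashimoto \cite{H2}). The first syzygies of $I_t$ are linear in every characteristic (Kurano \cite{Ku}). On the other hand, Hashimoto \cite{H1} discovered that $3$ is exceptional whenever $m\ge t+3$. Roberts and Weyman \cite{RW} derived this from the cohomology of Schur functors on a Grassmannian, and we follow their approach. To our knowledge, no prime other than $3$ was known to be exceptional. Our main result, Theorem~\ref{main}, states that
\[
\text{\emph{an odd prime $p$ is exceptional if and only if $p\le m-t$,}}
\]
and that $2$ is exceptional for all large $n$ if and only if $m\ge t+3$.

In Section 2 we show that no prime $p>m-t$ is exceptional, however large $n$ is. This is a short application of Bott's theorem for small weights, and it may be familiar to specialists.

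Section 3 contains the converse. The extra syzygies come from one Schur functor whose cohomology reaches a higher degree than characteristic zero allows. We compute this cohomology by moving a Frobenius twist from a tautological quotient bundle to a tautological subbundle.

In Section 4 we combine the two directions. We show that, for every prime $p$, already the second syzygies of a suitable $I_t$ are different in characteristic $p$. We then return to Ferrers graphs. In contrast with their edge ideals, their toric rings do not all have minimal resolutions over $\ZZ[1/N]$, for any $N$.

Section 5 treats chessboard and matching complexes. Their $3$-torsion was studied by Bouc \cite{Bo} and by Shareshian and Wachs \cite{SW}. Building on work of Andersen \cite{An}, Jonsson \cite{J1} found $5$-torsion in $M_{14}$. He then detected by computer the remaining entries in the last row of Table 1 \cite{J2}. We prove that this pattern continues: for every prime $p=2a+1$, the complexes
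\[
M_{a^2+4a+2}\qquad\text{and}\qquad M_{a^2+3a+1,\;a^2+3a+1}
\]
have $p$-torsion. We also find $2$-torsion in $M_{10,10}$.

\section{Betti numbers in large characteristic}

This section fixes the notation and proves that Lascoux's formula holds for $p>m-t$. Here and in Section 3 we assume only that $2\le t\le m,n$. We set $r=t-1$ and write $R=\Sym(E\otimes F)$, with $\dim E=m$ and $\dim F=n$.

By the straightening law, the Koszul complex of $R/I_t$ comes from an $\NN^m\times\NN^n$-graded complex of free abelian groups. Hence $\beta^p\ge\beta^0$ in each multidegree. The multidegrees supported on a submatrix give the Betti numbers of that submatrix. Therefore an exceptional prime stays exceptional when the matrix is enlarged.

Partitions are ordered by dominance, and $\lambda'$ is the conjugate of $\lambda$. We write $\nabla_\lambda$ and $\Delta_\lambda$ for the Schur and Weyl functors. Thus $\nabla_{(d)}=\Sym^d$, $\Delta_{(d)}=\Gamma^d$ is the divided power, $\nabla_{(1^d)}=\La^d$, and $\Delta_\lambda V=(\nabla_\lambda V^*)^*$. The simple functor $L_\lambda$ is the socle of $\nabla_\lambda$ and the head of $\Delta_\lambda$. Their other composition factors are of the form $L_\gamma$ with $\gamma<\lambda$. A functor is \emph{good} if it has a filtration whose quotients are Schur functors. The $e$-th Frobenius twist is denoted by $V^{[e]}$.

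Let $\GG$ be the Grassmannian of rank $r$ quotients of $F$, with tautological sequence $0\to\cR\to F\to\cQ\to0$. For $\chi\in\ZZ^n$, let $H^j(\chi)$ be the cohomology of the line bundle of weight $\chi$ on the flag variety of $F$. We use the following facts, valid over any field.

\begin{itemize}
\item[(A)] Tensor products of good functors are good. A good functor with highest weight $\lambda$ maps onto $\nabla_\lambda$ with good kernel \cite[II.4.16, II.4.21]{Ja}. In particular, $\La^{\lambda'}:=\La^{\lambda'_1}\otimes\La^{\lambda'_2}\otimes\cdots$ maps onto $\nabla_\lambda$, and the kernel is filtered by functors $\nabla_\gamma$ with $\gamma<\lambda$.

\item[(B)] $\La^d(E\otimes V)$ has a natural filtration with quotients $\Delta_{\lambda'}E\otimes\nabla_\lambda V$, one for each partition $\lambda$ of $d$ \cite[III.2]{ABW2}. It splits in characteristic zero.

\item[(C)] (Kempf vanishing \cite[II.4.5]{Ja}.) If $\chi$ is weakly decreasing, then $H^0(\chi)=\nabla_\chi F$ and $H^j(\chi)=0$ for $j>0$. Otherwise $H^0(\chi)=0$. The same holds for flag bundles. Consequently $H^j(\GG,\nabla_\alpha\cQ\otimes\nabla_\gamma\cR)=H^j(\alpha,\gamma)$, and similarly on every other Grassmannian.

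\item[(D)] There are equivariant isomorphisms
\[
\Tor_i^R(R/I_t,K)_d\cong H^{d-i}\bigl(\GG,\La^d(E\otimes\cR)\bigr).
\]
\end{itemize}

Statement (D) is the geometric technique of \cite[Theorem 5.1.2]{We}; see also \cite{RW}. It applies in every characteristic because, by the Cauchy filtration of symmetric powers and (C), the sheaf $\Sym(E\otimes\cQ)$ has global sections $R/I_t$ and no higher cohomology.

The next lemma is the standard step in Bott's theorem, carried out along a projective space.

\begin{Lemma}\label{bott}
Let $\chi=(\dots,c^k,b,\dots)$, where $c$ is repeated $k\ge1$ times.
\begin{itemize}
\item[(a)] If $1\le b-c\le k$, then $H^j(\chi)=0$ for all $j$.
\item[(b)] If $b-c>k$, and either $p=0$ or $b-c\le k+p$, then
\[
H^j(\chi)\cong H^{j-k}(\dots,b-k,(c+1)^k,\dots).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Forget the $k$ members of the flag that separate the displayed entries. This projection is the flag bundle of a vector bundle $\cW$ of rank $k+1$. Up to a line bundle from the base, our line bundle is the pullback of $(\det\cW)^c\otimes\mathcal O(c-b)$ from the bundle of lines in $\cW$.

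In case (a) all its direct images vanish. In case (b) the only nonzero one is the $k$-th. It equals $(\det\cW)^{c+1}\otimes\Gamma^e\cW$, where $e=b-c-k-1$. Since $p=0$ or $e<p$, we have $\Gamma^e\cW\cong\Sym^e\cW$. By (C), this bundle is also the only direct image of the line bundle of weight $(\dots,b-k,(c+1)^k,\dots)$.
\end{proof}

Call a partition $\lambda$ \emph{$s$-admissible} if $\lambda_s\ge r+s$ and $\lambda_{s+1}\le s$; the first condition is void for $s=0$. Set
\[
\lambda[s]=(\lambda_1-r,\dots,\lambda_s-r,\,s^r,\,\lambda_{s+1},\lambda_{s+2},\dots).
\]

\begin{Theorem}\label{large}
Assume that $p=0$ or $p>m-t$. Then $\beta^p_{i,d}=0$ unless $d-i=rs$ for some $s\ge0$. In that case
\[
\beta^p_{i,d}=\sum_\lambda\dim\nabla_{\lambda'}E\cdot\dim\nabla_{\lambda[s]}F,
\]
where $\lambda$ runs over the $s$-admissible partitions of $d$. In particular, $\beta^p_{i,d}=\beta^0_{i,d}$.
\end{Theorem}

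\begin{proof}
Only partitions with $\lambda_1\le m$ and at most $n-r$ parts contribute to the filtration (B) of $\La^d(E\otimes\cR)$. If $p>0$, they satisfy $\lambda_1\le r+p$. By (C) we have $H^j(\GG,\nabla_\lambda\cR)=H^j(0^r,\lambda)$.

Suppose that $\lambda_s\ge r+s$ and that we have shown $H^j(0^r,\lambda)\cong H^{j-rs}(\lambda[s])$. This is trivially so for $s=0$. There are three possibilities.
\begin{itemize}
\item If $\lambda_{s+1}\le s$, then $\lambda[s]$ is a partition. The only cohomology is $\nabla_{\lambda[s]}F$, in degree $rs$.
\item If $s<\lambda_{s+1}\le r+s$, all cohomology vanishes by Lemma~\ref{bott}(a).
\item If $\lambda_{s+1}>r+s$, Lemma~\ref{bott}(b) applies and lets us replace $s$ by $s+1$.
\end{itemize}
By (B) and (D), the stated value is therefore an upper bound for $\beta^p_{i,d}$. For $p=0$ it is attained, because the filtration splits. Since $\beta^p_{i,d}\ge\beta^0_{i,d}$, it is attained for $p>m-t$ as well.
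\end{proof}

An $s$-admissible partition has at least $s(r+s)$ boxes. Hence
\begin{equation}\label{zero}
\beta^0_{i,d}=0\qquad\text{if}\quad d<(s+1)(r+s+1)\quad\text{and}\quad d-i>rs .
\end{equation}

\section{Extra syzygies in small characteristic}

We now construct syzygies in the region \eqref{zero}. The quotients of the filtration (B) can have cohomology in several degrees, and much of it cancels. The first lemma says that the highest degree survives.

\begin{Lemma}\label{top}
Let $\lambda$ be a partition of $d$ with $\lambda_1\le m$. If $H^j(\GG,\nabla_\lambda\cR)\ne0$, then $\Tor_i^R(R/I_t,K)_d\ne0$ for some $i\le d-j$. The same holds within each weight space for the diagonal torus of $\GL(F)$.
\end{Lemma}

\begin{proof}
Suppose that these $\Tor$ groups vanish. Let $\gamma$ be a partition of $d$ with $\gamma_1\le m$. The bundle $\La^{\gamma'}\cR$ is a direct summand of $\La^d(E\otimes\cR)$. By (D), it has no cohomology in degrees $\ge j$. It maps onto $\nabla_\gamma\cR$, and the kernel is filtered by bundles $\nabla_\delta\cR$ with $\delta<\gamma$, so that $\delta_1\le m$. By induction on the dominance order, $\nabla_\gamma\cR$ has no cohomology in degrees $\ge j$. This is a contradiction for $\gamma=\lambda$. Taking a weight space is exact, which gives the last assertion.
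\end{proof}

Fix $s$ with $1\le s\le n-r$. Let $Y$ be the Grassmannian of rank $r+s$ quotients of $F$, with tautological sequence $0\to\cK\to F\to\cU\to0$. For a vector bundle $\mathcal M$ on $Y$, put
\[
\Phi^i(\mathcal M)=H^i\bigl(Y,(\det\cU)^s\otimes\mathcal M\bigr).
\]
From (C) and Lemma~\ref{bott}(a) we obtain:
\begin{align}
\Phi^i(\nabla_\gamma\cU)&=0 &&\text{for } i>0;\label{v1}\\
\Phi^i(\nabla_\gamma\cK)&=0 &&\text{for all } i, \text{ if } s<\gamma_1\le r+2s;\label{v2}\\
\Phi^i(\nabla_\gamma\cK)&=0 &&\text{for } i>0, \text{ if } \gamma_1\le s.\label{v3}
\end{align}
In the last case $\Phi^0(\nabla_\gamma\cK)=\nabla_{(s^{r+s},\gamma)}F$. Applying Frobenius to the tautological sequence and using \eqref{v1} with $\gamma=\emptyset$ gives
\begin{equation}\label{frob}
\Phi^i(\cU^{[e]})\cong\Phi^{i+1}(\cK^{[e]})\qquad\text{for } i\ge1 .
\end{equation}
Finally, let $Z$ be the variety of flags $\cK\subset\cR\subset F$, and let $\cS=\cR/\cK$, a bundle of rank $s$.

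\begin{Lemma}\label{reduce}
Let $\alpha$ be a partition with at most $s$ parts, and set $\lambda=(r+s+\alpha_1,\dots,r+s+\alpha_s)$. Then $H^j(Z,\nabla_\lambda\cS)\cong H^j(\GG,\nabla_\lambda\cR)$ and
\[
H^{rs+i}\bigl(Z,(\det\cS)^{r+s}\otimes\Delta_\alpha\cS\bigr)\cong\Phi^i(\Delta_\alpha\cU).
\]
In particular, if $\nabla_\alpha V\cong\Delta_\alpha V$ for $\dim V=s$, then
\[
H^{rs+i}(\GG,\nabla_\lambda\cR)\cong\Phi^i(\Delta_\alpha\cU).
\]
\end{Lemma}

\begin{proof}
The first isomorphism is (C) for the map $Z\to\GG$. The map $Z\to Y$ is the Grassmann bundle of rank $s$ subbundles of $\cU$. It has relative dimension $rs$ and relative canonical bundle $\omega=(\det\cS)^{r+s}\otimes(\det\cU)^{-s}$. By (C), the only direct image of $(\Delta_\alpha\cS)^*=\nabla_\alpha\cS^*$ is $\nabla_\alpha\cU^*$, in degree zero. By relative duality, the only direct image of $\omega\otimes\Delta_\alpha\cS$ is $\Delta_\alpha\cU$, in degree $rs$.
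\end{proof}

The main result of this section is:

\begin{Theorem}\label{odd}
Let $p$ be a prime and $s\ge1$ an integer such that $2s<p\le 2s+r$. Assume that $m,n\ge t+p$, and set $d=s(r+s)+p$. Then
\[
\beta^p_{i,d}>0=\beta^0_{i,d}\qquad\text{for some } i\le s(s+2).
\]
\end{Theorem}

\begin{proof}
We may assume that $n=r+p+1$, so that $\cK$ has rank $p-s+1$. For $0\le j<p$, let $\nabla^j$, $\Delta^j$ and $L^j$ be the functors attached to the hook $(p-j,1^j)$, and set $L^p=0$. Then $L^0V=V^{[1]}$. The structure of Schur algebras in degree $p$ (see \cite{Xi}) gives exact sequences
\begin{equation}\label{hooks}
0\to L^j\to\nabla^j\to L^{j+1}\to0,\qquad 0\to L^{j+1}\to\Delta^j\to L^j\to0 .
\end{equation}
We divide the argument into three steps.

{\bf (I)} Hooks with more than $p-s+1$ rows vanish on $\cK$. So \eqref{hooks} gives a resolution
\[
0\to\cK^{[1]}\to\nabla^0\cK\to\nabla^1\cK\to\cdots\to\nabla^{p-s}\cK\to0 .
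\]
For $j<p-s$ we have $s<p-j\le r+2s$. By \eqref{v2}, these terms have no cohomology. The last term is covered by \eqref{v3}. Hence $\Phi^i(\cK^{[1]})=0$ for $i\ne p-s$, and
\[
\Phi^{p-s}(\cK^{[1]})\cong\nabla_\mu F,\qquad \mu=(s^{r+s+1},1^{p-s}).
\]
This is nonzero, because $\mu$ has exactly $n$ parts.

{\bf (II)} For $i\ge1$, it follows from \eqref{hooks}, \eqref{v1} and \eqref{frob} that
\[
\Phi^i(L^j\cU)\cong\Phi^{i+j}(\cU^{[1]})\cong\Phi^{i+j+1}(\cK^{[1]}).
\]
Put $e=p-2s\ge1$. By Step (I), $\Phi^e(L^{s-1}\cU)\cong\nabla_\mu F$, while $\Phi^i(L^s\cU)=0$ for all $i\ge e$. The second sequence in \eqref{hooks} now yields
\[
\Phi^e(\Delta^{s-1}\cU)\cong\nabla_\mu F\ne0 .
\]

{\bf (III)} Let $\alpha=(p-s+1,1^{s-1})$. If $\dim V=s$, then
\[
\nabla_\alpha V=\det V\otimes\Sym^{p-s}V\cong\Delta_\alpha V,
\]
since $p-s<p$. The partition $\lambda$ of Lemma~\ref{reduce} has $d$ boxes, and $\lambda_1=r+p+1\le m$. That lemma and Step (II) show that $H^{rs+e}(\GG,\nabla_\lambda\cR)\ne0$. By Lemma~\ref{top}, $\beta^p_{i,d}>0$ for some $i\le d-rs-e=s(s+2)$.

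For this $i$ we have $d-i>rs$. Moreover, $p\le 2s+r$ means that $d<(s+1)(r+s+1)$. Thus $\beta^0_{i,d}=0$ by \eqref{zero}.
\end{proof}

No $s$ satisfies the hypothesis of Theorem~\ref{odd} when $p=2$. In that case we use functors of degree four.

\begin{Theorem}\label{two}
\begin{itemize}
\item[(a)] If $m\ge t+3$ and $n\ge t+8$, then $\beta^2_{i,2t+6}>0=\beta^0_{i,2t+6}$ for some $i\le7$.
\item[(b)] If $t\ge3$ and $m,n\ge t+4$, then $\beta^2_{i,t+4}>0=\beta^0_{i,t+4}$ for some $i\le3$.
\end{itemize}
\end{Theorem}

\begin{proof}
In (a) we take $s=2$ and $n=r+9$. In (b) we take $s=1$ and $n=r+5$. In both cases $r+2s\ge4$.

{\bf (I)} Say that a polynomial functor $M$ of degree at most four has \emph{amplitude} $\le e$ if $\Phi^i(M\cU)=\Phi^i(M\cK)=0$ for all $i>e$. This property is preserved by extensions. Good functors have amplitude $\le0$, by \eqref{v1}--\eqref{v3}. The exact sequence
\[
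0\to V^{[1]}\to\Sym^2V\to\La^2V\to0
\]
shows that $V^{[1]}$ and $L_{(3,1)}V=\La^2V\otimes V^{[1]}$ have amplitude $\le1$. Since $L_{(1^4)}=\La^4$ is good, the inclusion $L_{(2,1,1)}\subset\nabla_{(2,1,1)}$ shows that $L_{(2,1,1)}$ has amplitude $\le1$. In the same way, $L_{(2,2)}V=(\La^2V)^{[1]}$ has amplitude $\le2$.

Filtering the symmetric algebra by the powers of the ideal generated by the squares, and dualizing, gives a surjection $\Gamma^4V\to(\Gamma^2V)^{[1]}$. Its kernel has the factors $L_{(3,1)}V$ and $\La^4V$. There is a further surjection $(\Gamma^2V)^{[1]}\to V^{[2]}$, with kernel $L_{(2,2)}V$. Therefore
\begin{equation}\label{C}
C:=\Phi^3(\Gamma^4\cK)\cong\Phi^3\bigl((\Gamma^2\cK)^{[1]}\bigr)\cong\Phi^3(\cK^{[2]}).
\end{equation}
The bar complex of the exterior algebra is a right resolution of $\Gamma^4$ by tensor products of exterior powers. It has length three, and its last map is multiplication. Its terms are good, so
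\begin{equation}\label{coker}
C=\operatorname{coker}\Bigl(\bigoplus_{a=1}^3\Phi^0(\La^a\cK\otimes\La^{4-a}\cK)\longrightarrow\Phi^0(\La^4\cK)\Bigr).
\end{equation}

{\bf (II)} We prove (b). Comultiplication embeds $\La^4\cK$ in $\La^a\cK\otimes\La^{4-a}\cK$. The quotient is filtered by bundles $\nabla_\gamma\cK$ with $\gamma_1=2$, and these have no cohomology by \eqref{v2}. Hence the maps in \eqref{coker} are multiplications by $\binom4a$, which is even. Thus $C=\Phi^0(\La^4\cK)=\det F$.

The kernel of $\Gamma^4V\to V^{[2]}$ has amplitude $\le2$. So $\Phi^2(\Gamma^4\cU)$ maps onto $\Phi^2(\cU^{[2]})$, which is isomorphic to $C$ by \eqref{frob} and \eqref{C}. Lemma~\ref{reduce} with $\alpha=(4)$ gives $H^{r+2}(\GG,\Sym^{r+5}\cR)\ne0$. Since $r+5<2(r+2)$, the claim follows from Lemma~\ref{top} and \eqref{zero}.

{\bf (III)} For (a), we first show that $C$ maps onto $(\det F)^2\otimes\La^{10}F^*$. Here $\cP=\cK^*$ is a rank $7$ quotient of $F^*$. Up to the constant factor $(\det F)^2$, the maps in \eqref{coker} are obtained by taking global sections of
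\[
\La^{7-a}\cP\otimes\La^{3+a}\cP\longrightarrow\La^7\cP\otimes\La^3\cP\qquad(a=1,2,3).
\]
This map moves $a$ factors from the second exterior power to the first, by comultiplication followed by multiplication.

By (A) and (C), every section of the source comes from $\La^{7-a}F^*\otimes\La^{3+a}F^*$. The sections of the target form $\nabla_{(2^3,1^4)}F^*$. By \cite[Theorem II.2.16]{ABW2}, this is the quotient of $\La^7F^*\otimes\La^3F^*$ by the images of the spaces $\La^{7+c}F^*\otimes\La^{3-c}F^*$, $c=1,2,3$, under the analogous maps in the other direction. Thus $C$ is the quotient of $\La^7F^*\otimes\La^3F^*$ by the images of six maps.

Compose each of these maps with the product $\La^7F^*\otimes\La^3F^*\to\La^{10}F^*$. The result is the product map multiplied by
\[
\binom{3+a}{a}=4,\ 10,\ 20\qquad\text{or}\qquad\binom{7+c}{c}=8,\ 36,\ 120 .
\]
All six numbers are even, so the product factors through $C$. Note that $\La^{10}F^*\ne0$, as $n\ge10$.

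{\bf (IV)} Apply Frobenius to the exact sequence
\[
0\to\Gamma^2\cK\to\cK\otimes F\to\La^2F\to\La^2\cU\to0 .
\]
We have $\Phi^i(\mathcal O)=0$ for $i\ge1$ and $\Phi^i(\cK^{[1]})=0$ for $i\ge2$. It follows that
\[
\Phi^1\bigl((\La^2\cU)^{[1]}\bigr)\cong\Phi^3\bigl((\Gamma^2\cK)^{[1]}\bigr)\cong C .
\]
The kernel of $\Delta_{(2,2)}\to L_{(2,2)}$ has only the factors $L_{(2,1,1)}$ and $\La^4$, so it has amplitude $\le1$. Hence $\Phi^1(\Delta_{(2,2)}\cU)$ maps onto $C$. Lemma~\ref{reduce} with $\alpha=(2,2)$ and Step (III) give an equivariant surjection
\begin{equation}\label{surj}
H^{2r+1}(\GG,\nabla_{(r+4,r+4)}\cR)\longrightarrow(\det F)^2\otimes\La^{10}F^* .
\end{equation}
Since $r+4\le m$ and $2r+8<3(r+3)$, we conclude by Lemma~\ref{top} and \eqref{zero}.
\end{proof}

\section{Characterization of the exceptional primes}

In this section we return to the convention $2\le t\le m\le n$ and collect the consequences of the preceding results.

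\begin{Theorem}\label{main}
Let $I_t$ be the ideal of $t\times t$ minors of a generic $m\times n$ matrix, where $2\le t\le m\le n$.
\begin{itemize}
\item[(a)] For an odd prime $p$, the graded Betti numbers of $I_t$ in characteristic $p$ agree with those in characteristic zero if and only if $p>m-t$.
\item[(b)] In characteristic two they agree if $m\le t+2$. They differ if $m\ge t+3$ and $n\ge t+8$, and also if $t\ge3$ and $m\ge t+4$.
\end{itemize}
\end{Theorem}

\begin{proof}
For (a), use Theorem~\ref{large}, and Theorem~\ref{odd} with $s=(p-1)/2$. The first claim of (b) is Theorem~\ref{large} for $m\le t+1$ and Hashimoto's theorem \cite{H2} for $m=t+2$. The other claims are Theorem~\ref{two}.
\end{proof}

For large minors, the dependence on $p$ appears at the first step where it can.

\begin{Corollary}
Let $p\le t+1$ be a prime, with $(t,p)\ne(2,2)$. Set $q=p$ if $p$ is odd, and $q=4$ if $p=2$. If $m\ge t+q$, then
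\[
\beta^p_{3,t+q}>0=\beta^0_{3,t+q}.
\]
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{odd} with $s=1$, or Theorem~\ref{two}(b). The index $i\le3$ found there equals $3$, because $\Tor_1$ is concentrated in degree $t$ and, by \cite{Ku}, $\Tor_2$ is concentrated in degree $t+1$.
\end{proof}

A graded free resolution over $\ZZ[1/N]$ is \emph{minimal} if the entries of its differentials have no constant terms. For a graded quotient of a polynomial ring that is free over $\ZZ$, such a resolution exists if and only if the Betti numbers in every characteristic $p\nmid N$ agree with those in characteristic zero \cite[Chapter 4]{Ro}. We obtain:

\begin{Corollary}
If $m\ge t+3$ and $n\ge t+8$, then $I_t$ has a minimal free resolution over $\ZZ[1/N]$ if and only if every prime $p\le m-t$ divides $N$.
\end{Corollary}

We now turn to Ferrers graphs.

\begin{Corollary}\label{ferrers}
The Betti numbers of the toric ring $K[G_\lambda]$ in characteristic $p$ differ from those in characteristic zero in each of the following cases:
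\begin{itemize}
\item[(a)] $p$ is odd and $\lambda_{p+2}\ge p+2$;
\item[(b)] $p=2$ and $\lambda_5\ge10$.
\end{itemize}
For rectangular $\lambda$ and odd $p$, the condition in (a) is also necessary.
\end{Corollary}

\begin{proof}
The graph contains $K_{p+2,p+2}$ in case (a) and $K_{5,10}$ in case (b). In the multidegrees supported on the vertices of this subgraph, the Koszul complex of $K[G_\lambda]$ is that of the subgraph. A toric ring is free over $\ZZ$, so no Betti number decreases in characteristic $p$. Now apply Theorem~\ref{main} with $t=2$.
\end{proof}

The same proof applies to every bipartite graph containing one of these subgraphs. It also applies to every ladder determinantal ideal whose ladder contains a matrix for which $p$ is exceptional. These ideals define rings that are free over $\ZZ$, because the minors form a Gr\"obner basis \cite{Na}.

\begin{Remark}
For $p=2$, Theorem~\ref{main} leaves undecided the sizes $m=t+3\le n\le t+7$ and, when $t=2$, the sizes $5\le m\le n\le9$. We do not know whether the condition in Corollary~\ref{ferrers}(a) is necessary for non-rectangular shapes.
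\end{Remark}

\section{Torsion in chessboard and matching complexes}

The part of the Koszul complex of $R/I_2$ in multidegree $(1^d;1^d)$ is the augmented chain complex of $M_{d,d}$. So the syzygies of Section 3 suggest where to look for torsion. For odd primes we find it by a direct argument, which also works for matching complexes.

Let $C$ be the augmented oriented chain complex of $M_{d,d}$ or $M_N$ over the $p$-adic integers. We index it so that $C_k$ is spanned by the matchings with $k$ edges; thus $H_k(C)$ is the reduced homology in dimension $k-1$. The group $\mathfrak S_d\times\mathfrak S_d$, respectively $\mathfrak S_N$, acts on $C$. Let $\partial^*$ be the transpose of $\partial$, and let $\Box=\partial\partial^*+\partial^*\partial$. Write $S^\eta$ for the Specht module, and $c(\eta)=\sum_{(i,j)\in\eta}(j-i)$. In characteristic zero the following is known.

\begin{itemize}
\item[(E)] (Friedman and Hanlon \cite{FH}.) For $M_{d,d}$, the multiplicity of $S^\eta\otimes S^\theta$ in $C_k$ is the number of partitions $\nu$ of $k$ such that $\eta/\nu$ and $\theta/\nu'$ are horizontal strips. The operator $\Box$ acts on it by $c(\eta)+c(\theta)+d$.

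\item[(F)] (Bouc \cite{Bo}, Dong and Wachs \cite{DW}.) For $M_N$, the multiplicity of $S^\eta$ in $C_k$ is the number of partitions $\nu$ of $2k$ such that $\eta/\nu$ is a horizontal strip and $\nu_i=\nu_i'+1$ whenever $\nu_i\ge i$. The operator $\Box$ acts on it by $c(\eta)$.
\end{itemize}

We also use standard modular representation theory \cite[Chapters 6 and 7]{JK}. Represent $\eta$ by its \emph{beads} $\eta_i-i$, $i\ge1$. Adding a $p$-rim hook raises one bead by $p$. Let $D^\theta$ be the simple module attached to a $p$-regular partition $\theta$. It is self-dual, and it occurs in $S^\eta$ only if $\eta\le\theta$ and $\eta,\theta$ have the same $p$-core. The partitions obtained from a given core by raising one bead are totally ordered by the position of that bead. For such a $\theta$, the module $D^\theta$ occurs exactly in $S^\theta$ and in the next lower Specht module. Finally, if $\eta_1=\theta_1$, then deleting both first rows does not change the multiplicity of $D^\theta$ in $S^\eta$ \cite{Jm}.

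\begin{Lemma}\label{lap}
Let $D$ be a simple module in characteristic $p$. Consider the irreducible constituents of $C\otimes\QQ$ whose reduction modulo $p$ contains $D$. Assume that there is at least one, that they occur only in $C_k$ and $C_{k+1}$, and that $\Box$ acts on each by a nonzero multiple of $p$. Then $H_k(C)$ has $p$-torsion.
\end{Lemma}

\begin{proof}
Let $P$ be the $p$-adic projective cover of $D$. Then $\Hom(P,C)$ is a nonzero complex of lattices, concentrated in degrees $k+1$ and $k$. Since $\Box$ is invertible on it over $\QQ_p$, its differential is injective with finite cokernel $\Hom(P,H_k(C))$.

Suppose that this cokernel is zero. Then $D$ is not a composition factor of the homology of $C/pC$. Being self-dual, it is not a factor of the cohomology either. So both $\partial$ and $\partial^*$ are isomorphisms between the two terms of $\Hom(P,C)$. Hence $\Box$ is invertible over $\ZZ_p$, which contradicts the assumption on its eigenvalues.
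\end{proof}

\begin{Theorem}\label{torsion}
Let $p=2a+1$ be an odd prime.
\begin{itemize}
\item[(a)] For $d=a^2+3a+1$, the group $\widetilde H_{a^2+2a-1}(M_{d,d};\ZZ)$ has $p$-torsion.
\item[(b)] For $N=a^2+4a+2$ and $k=a(a+3)/2$, the group $\widetilde H_{k-1}(M_N;\ZZ)$ has $p$-torsion.
\end{itemize}
\end{Theorem}

\begin{proof}
(a) The $p$-core $(a^{a+1})$ has as beads $a-1,\dots,-1$ and all integers $\le-a-2$. The beads that can be raised are, in decreasing order, $a-1,\dots,-1,-2a-3,\dots$. Raising $-1$ and $-2a-3$ gives, respectively,
\[
\eta=(p,(a+1)^a)\qquad\text{and}\qquad\mu=(a^{a+2},1^{a+1}).
\]
Hence $D^\eta$ occurs exactly in $S^\eta$ and $S^\mu$. We take $D=D^\eta\otimes D^\eta$.

If $\mu/\nu$ is a horizontal strip, then $\nu'_1\ge2a+2$, so $\nu'$ is contained in neither $\eta$ nor $\mu$. By (E), the only constituent to consider is $S^\eta\otimes S^\eta$. For it, both $\nu$ and $\nu'$ must contain $((a+1)^a)$ and have at most $a+1$ rows. Thus $\nu$ is the square of side $a+1$, or that square with its corner box removed. These shapes have $a^2+2a+1$ and $a^2+2a$ boxes, and both occur. The eigenvalue is
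\[
2c(\eta)+d=a(3a+1)+a^2+3a+1=p^2 .
\]
Lemma~\ref{lap} applies.

(b) Let $\theta=(p+1,(a+2)^a)$ and $D=D^\theta$. The $p$-core of $\theta$ is $(a^a)$, and $N=a^2+2p$. Let $S^\eta$ be a constituent of $C\otimes\QQ$ whose reduction contains $D$. Then $\eta_1\le p+1$. Moreover $\eta_1'\le\eta_1$, since $\eta'_1\le\nu'_1+1=\nu_1$ for every nonempty $\nu$ in (F).

Suppose that $\eta_1\le p$. Then $\eta$ fits in a $p\times p$ square, so its beads differ from those of the core only within $[-p,p-1]$. This interval contains two positions in each residue class modulo $p$. The beads of the core in it are $0,\dots,a-1$ and $-p,\dots,-a-1$. So only one class, that of $a$, has exactly one of its two positions filled. Hence at most one $p$-rim hook can be added. This contradicts $|\eta|=a^2+2p$.

Therefore $\eta_1=p+1$, and we may delete the first rows. The partition $((a+2)^a)$ is obtained from the core $((a+1)^{a-1})$ by raising the bead $-a$. The next lower bead that can be raised is $-2a$, and raising it gives $((a+1)^a,1^a)$. So $\eta$ is $\theta$ or
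\[
\zeta=(p+1,(a+1)^a,1^a).
\]
We list the shapes $\nu$ allowed by (F).
\begin{itemize}
\item For $\theta$, we have $\nu=(x,(a+2)^{a-1},y)$ with $x\ge a+2\ge y$. The conditions $\nu_i=\nu'_i+1$ force $x=a+2$ and $y\in\{a,a+2\}$.
\item For $\zeta$, we have $\nu=(x,(a+1)^{a-1},y,1^{a-1},z)$ with $1\le y\le a+1$ and $z\in\{0,1\}$. The conditions force $y=1$ and $x=p+z$.
\end{itemize}
In both cases the two shapes have $2k$ and $2k+2$ boxes. Finally, $c(\theta)=p(a+1)$ and $c(\zeta)=p$. Lemma~\ref{lap} applies.
\end{proof}

\begin{Corollary}
Let $p=2a+1$ be an odd prime. The Betti numbers of the ideal of $2\times2$ minors of a generic symmetric matrix of size at least $a^2+4a+3$ are different in characteristics $p$ and zero.
\end{Corollary}

\begin{proof}
These Betti numbers are computed by the part of even degree of the Koszul complex of $\ZZ[x_0,\dots,x_N]$ on all quadratic monomials, where $N=a^2+4a+2$. In multidegree $(0,1^N)$ this Koszul complex is the chain complex of $M_N$. This settles the case of even $N$.

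If $N$ is odd, use the multidegree $(N+1,2^N)$, whose total degree is even. We may first factor out the nonzerodivisor $x_0^2$. Then degree $N+1$ in $x_0$ requires all $N$ exterior generators $x_0x_i$ and one further factor $x_0$. What remains is again the chain complex of $M_N$, shifted by $N$.
\end{proof}

We finish with the prime $2$, where we go back to the cohomology of Section 3.

\begin{Theorem}\label{ten}
The group $\widetilde H_6(M_{10,10};\ZZ)$ has $2$-torsion.
\end{Theorem}

\begin{proof}
Let $K$ have characteristic two, and take $r=1$, $s=2$ and $n=10$. For an equivariant bundle $\mathcal M$, let $h^j(\mathcal M)$ be the weight space $(1^{10})$ of its $j$-th cohomology. By (D),
\[
h^3(\cR^{\otimes10})=\widetilde H_6(M_{10,10};K).
\]
The corresponding rational homology vanishes by \eqref{zero}, and $M_{10,10}$ is $5$-connected \cite{BLVZ}. By universal coefficients, it suffices to show that $h^3(\cR^{\otimes10})\ne0$.

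{\bf (I)} We claim that $h^3(\nabla_{(6,4)}\cR)\ne0$. The bundle $\cU$ has rank three, so $\La^4\cU=0$ and $L_{(2,1,1)}\cU=\nabla_{(2,1,1)}\cU$. Arguing as in Step (I) of Theorem~\ref{two}, we see that $\Phi^2$ vanishes on all composition factors of $\Delta_{(3,1)}\cU$. By Lemma~\ref{reduce},
\[
H^4\bigl(Z,(\det\cS)^4\otimes\Gamma^2\cS\bigr)=\Phi^2(\Delta_{(3,1)}\cU)=0 .
\]
So the map $(\det\cS)^4\otimes\cS\otimes\cS\to(\det\cS)^5$ is surjective on $H^3$. In characteristic two it factors through $(\det\cS)^4\otimes\Sym^2\cS=\nabla_{(6,4)}\cS$. Hence $H^3(\GG,\nabla_{(6,4)}\cR)$ maps onto $H^3(\GG,\nabla_{(5,5)}\cR)$. The latter maps onto $\det F$ by \eqref{surj}, which proves the claim.

{\bf (II)} We claim that $h^j(\nabla_\gamma\cR)=0$ whenever $j\ge4$, $|\gamma|=10$ and $\gamma_1\le6$. Apply Lemma~\ref{top} with $m=6$, and then (D) with $E$ and $F$ exchanged. This reduces the claim to $H^j(\mathbb P^5,\cR_E^{\otimes10})=0$ for $j=4,5$, where $\cR_E$ is the tautological subbundle of rank five. By Serre duality, (A) and (C), it is enough to show that $H^0(\chi)=H^1(\chi)=0$ for
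\[
\chi=(-6,-\eta_5,-\eta_4,\dots,-\eta_1),
\]
where $\eta$ is any partition of $10$ with at most five parts.

Since $\eta_5\le2$, we have $\chi_1<\chi_2$, and so $H^0(\chi)=0$. Project along the $\mathbb P^1$ attached to the first two entries. Then $H^1(\chi)$ is the space of sections of a bundle whose weights are $\chi+(c,-c,0,\dots,0)$ with $0<c<\chi_2-\chi_1$. It can be nonzero only if one of these weights is weakly decreasing, that is, if
\[
-6+c\ge-\eta_5-c\ge-\eta_4 .
\]
These inequalities give $2\eta_4\ge6+\eta_5$. Then $|\eta|\ge4\eta_4\ge12$, which is impossible.

{\bf (III)} The partition $(6,4)$ is $2$-regular. So the indecomposable tilting functor $T$ of highest weight $(6,4)$ is a direct summand of the tenth tensor power \cite{Ma}. By (A), $T\cR$ maps onto $\nabla_{(6,4)}\cR$, and the kernel is filtered by bundles $\nabla_\gamma\cR$ with $\gamma_1\le6$. By Step (II), the induced map on $h^3$ is surjective. By Step (I), $h^3(T\cR)\ne0$. Hence $h^3(\cR^{\otimes10})\ne0$.
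\end{proof}

Theorems~\ref{torsion}(a) and \ref{ten} together show that every prime occurs as torsion in the homology of a chessboard complex. We do not know whether a matching complex can have $2$-torsion.

\end{document}
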